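# Orthonormal bases do not imply the axiom of choice, and algebraic closures do not imply the prime ideal theorem

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct a model of ZF in which every Hilbert space has an orthonormal basis, every metric space is paracompact, every field has a unique algebraic closure, and some set has no linear order. We also show that the first two statements do not imply the axiom of choice even with any prescribed amount of dependent choice.

## 1. Introduction

Consider three classical consequences of the axiom of choice (AC).

* **ONB.** Every real or complex Hilbert space has an orthonormal basis.
* **ST** (Stone). Every metric space has a σ-discrete base and is paracompact.
* **ACL** (Steinitz). Every field has an algebraic closure, unique up to isomorphism over that field.

As in [2], a Hilbert space is an inner product space in which every Cauchy net converges. Under dependent choice (DC) this is equivalent to sequential completeness. BPI denotes the Boolean prime ideal theorem. It implies that every set can be linearly ordered.

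### Previous results

Brunner [3] found a failure of ONB in set theory with atoms. Blackadar, Farah and Karagila [2] showed that ONB is unprovable in ZF, and that it holds for spaces with a well-orderable dense subset.

Paracompactness of metric spaces follows neither from DC (Good, Tree and Watson [5]) nor from BPI (Corson [4]). Howard, Keremedis, Rubin and Stanley [8] showed that it is strictly weaker than multiple choice in set theory with atoms. That does not decide the question in ZF, where multiple choice is equivalent to AC.

Läuchli [12] showed that ACL needs some choice. Banaschewski [1] derived it from BPI.

To my knowledge, it has remained open whether, over ZF, ONB implies AC, whether Stone's theorem implies AC, and whether ACL implies BPI. We answer all three questions negatively.

### New results

**Theorem A.** If ZF is consistent, so is ZF + ONB + ST + ACL + "some set has no linear order". In particular, the three statements together do not imply BPI.

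**Theorem B.** Let $\kappa$ be regular and uncountable in $L$. There is a generic extension of $L$, adding no sequences of ordinals of length $<\kappa$, with an inner model of ZF + $\mathrm{DC}_{<\kappa}$ + ONB + ST + ¬AC.

Thus ONB does not imply AC under either definition of completeness.

**Theorem C.** ONB and ST hold in the basic Cohen model. Hence ONB + ST + BPI does not imply countable choice.

### Method and credit

We follow Zapletal's idea [15] of deriving fragments of choice from dynamical properties of an ideal of supports. We use two such properties. An amalgamation property gives ONB and ST. An integer-valued invariant mean gives ACL.

Zapletal works with atoms. Our statements quantify over structures of all ranks, so the usual transfer theorems do not apply. We therefore work directly with partial symmetries of generic objects.

Property (C) below is a form of the Halpern–Lévy continuity lemma [6]. Section 3 is modelled on the Hoeffding decomposition and on the commuting projections of Jahel and Tsankov [9]. Obtaining DC from generic objects that enumerate earlier ones is an idea of Pincus [14]; see also [7]. The structure in Section 6 is a variant of Läuchli's [13].

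## 2. A dynamical criterion

Work in a model $W$ of ZFC with a fixed parameter $\mathbb A$. "Definable from $z$" means ordinal definable in $W$ from $\mathbb A$ and $z$.

Let $\mathcal S$ be a nonempty definable set of sets, called *supports*. Assume that:

* $\mathcal S$ is closed under binary unions and intersections;
* $\mathcal S$ is well-founded under inclusion;
* if $t\subseteq s$ are supports, then $t$ is definable from $s$.

Let $D_s$ be the class of sets definable from $s$. There is a definable class function $\Phi$ with $D_s=\{\Phi(s,\alpha):\alpha\in\mathrm{Ord}\}$. This well-orders $D_s$ canonically and uniformly in $s$.

Let $N$ be the class of sets hereditarily in $\bigcup_sD_s$. It is a transitive model of ZF [10, Chapter 13]. Every subset of $N$ that lies in some $D_s$ belongs to $N$. We assume $\mathcal S\subseteq N$, which will be evident in the examples.

Suppose that for each $\delta$ below a fixed infinite cardinal we have a collection of bijections between supports, called *$\delta$-maps*. Consider two properties.

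**(C) Continuity.** Let $\varphi(s_1,\dots,s_n)$ be a statement about supports that is true in $W$, with $\mathbb A$ and ordinals as parameters. For all large $\delta$, every $\delta$-map $f$ with domain $\bigcup_k s_k$ satisfies $\varphi(f[s_1],\dots,f[s_n])$.

**(A) Amalgamation.** Let $s,t$ be supports and $c=s\cap t$. For all large $\delta$ there is a graph $(I,\sim)\in D_c$, with loops allowed and $s\in I\subseteq\mathcal S$, such that:

1. every finite subset of $I$ has a common neighbour;
2. if $s_1,\dots,s_n\in I$ and $s_j\sim s_k$ for $j\ne k$, then there is a support $t'$ such that, for each $k$, some $\delta$-map on $s\cup t$ sends $(s,t,c)$ to $(s_k,t',c)$.

**Theorem 2.1.** If (C) and (A) hold, then $N$ satisfies ONB and ST.

The proof occupies Sections 3 and 4. It uses the hypotheses only through the following lemma.

**Lemma 2.2.** Let $x\in D_s$, $y\in D_t$ and $c=s\cap t$. Let $R\in D_c$ be a binary relation with $xRy$. Then $D_c$ contains a graph $I\subseteq\mathcal S$ and a family $(x_i)_{i\in I}$ of members of $\operatorname{dom}R$ such that:

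* $x$ is one of the $x_i$;
* every finite subset of $I$ has a common neighbour;
* for pairwise adjacent $i_1,\dots,i_n$ there is $y'$ with $x_{i_k}Ry'$ for all $k$.

*Proof.* Write $x=\Phi(s,\alpha)$, $y=\Phi(t,\beta)$ and $R=\Phi(c,\gamma)$. Take $\delta$ large enough for (A), and for (C) applied to the statement $xRy$. Put $x_i=\Phi(i,\alpha)$ and $y'=\Phi(t',\beta)$. The case $n=1$ gives $x_i\in\operatorname{dom}R$. ∎

## 3. Orthonormal bases

We use three theorems of ZF about Hilbert spaces, all in [2]. Nonempty closed convex sets have unique points of least norm. Closed subspaces have orthogonal projections. The transfinite Gram–Schmidt process canonically turns a well-ordered set of vectors into an orthonormal basis of its closed span.

Let $H$ be a Hilbert space of $N$ whose structure lies in $D_o$. In this section all supports contain $o$, and all Hilbert space operations are performed in $N$. Let $H_s$ be the closed span of $H\cap D_s$.

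**Lemma 3.1.** If $x\in H\cap D_s$ and $x\perp H_{s\cap t}$, then $x\perp H_t$.

*Proof.* Put $c=s\cap t$. Suppose $\langle x,y\rangle\neq0$ for some $y\in H\cap D_t$. After multiplying by rationals, and by $\sqrt{-1}$ if needed, we may assume $\|x\|,\|y\|\le1$ and $\operatorname{Re}\langle x,y\rangle>r$ for a rational $r>0$. Apply Lemma 2.2 to
$$R=\{(x',y')\in H^2:\ \|x'\|,\|y'\|\le1,\ x'\perp H_c,\ \operatorname{Re}\langle x',y'\rangle>r\}.$$

For finite $E\subseteq I$, let $C_E$ be the closed convex hull of those $x_i$ for which $i$ is adjacent to every member of $E$. Let $z_E$ be its point of least norm. If $E\subseteq E'$, then $C_{E'}\subseteq C_E$, so
$$\|z_{E'}-z_E\|^2\le\|z_{E'}\|^2-\|z_E\|^2 .$$
The norms are increasing and bounded, so $(z_E)$ is a Cauchy net in $N$. Its limit is definable from $c$, and therefore lies in $H_c$. The limit is also orthogonal to $H_c$, so it is $0$. Since the norms increase, $z_E=0$ for every $E$.

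Thus $0\in C_E$ for all $E$. We can therefore choose pairwise adjacent $i_1,i_2,\dots$ with
$$\operatorname{Re}\langle x_{i_{n+1}},\,x_{i_1}+\dots+x_{i_n}\rangle<1/2.$$
Then $\|x_{i_1}+\dots+x_{i_n}\|^2\le2n$. Pairing this sum with the vector $y'$ from Lemma 2.2 shows that its norm is at least $nr$. This is impossible for $n>2/r^2$. ∎

Define
$$H_s^\circ=H_s\cap\bigcap_{o\subseteq t\subsetneq s}H_t^\perp,\qquad Z_s=H_s^\circ\cap D_s .$$
The projection onto $H_s^\circ$ is definable from $s$, so it maps $H\cap D_s$ into $Z_s$. Hence $Z_s$ spans a dense subspace of $H_s^\circ$.

If $s\ne t$, we may assume $s\cap t\subsetneq s$. Lemma 3.1 then gives $Z_s\perp H_t$. So the spaces $H_s^\circ$ are pairwise orthogonal. By well-founded induction their closed span contains every $H_s$, and hence equals $H$.

Apply Gram–Schmidt to each $Z_s$ in its canonical well-order. The union of the resulting sets is an orthonormal basis of $H$. It is definable from $o$, so it belongs to $N$. This proves ONB.

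## 4. Paracompactness

Let $(M,d)\in N\cap D_o$ be a metric space. Again all supports contain $o$. The letters $\varepsilon,\eta,\eta',r$ denote positive rationals.

Say that $s$ *$\varepsilon$-supports* $x$ if $x\in Y\subseteq M$ for some $Y\in D_s$ of diameter at most $\varepsilon$. Let $\sigma_\eta(x)$ be the intersection of all supports that $\eta$-support $x$. By well-foundedness this equals a finite intersection, so it is a support. If $\eta<\eta'$, then $\sigma_{\eta'}(x)\subseteq\sigma_\eta(x)$.

**Lemma 4.1.**

1. If $s$ $\varepsilon$-supports $x$ and $d(x,y)<r$, then $s$ $(\varepsilon+2r)$-supports $y$.
2. If $s$ and $t$ both $\varepsilon$-support $x$, then $s\cap t$ $8\varepsilon$-supports $x$.
3. Given $x$ and $\varepsilon$, the support $\sigma_\eta(x)$ $\varepsilon$-supports $x$ for all small $\eta$.

*Proof.* (1) Take the $r$-neighbourhood of the witnessing set.

(2) Apply Lemma 2.2 to the two witnessing sets and the relation "$Y,Z$ are nonempty subsets of $M$ with $\operatorname{diam}(Y\cup Z)\le2\varepsilon$". We obtain sets $Y_i$. If $i\sim j$, every point of $Y_i$ is within $4\varepsilon$ of every point of $Y_j$. Any two vertices have a common neighbour, so $\bigcup_iY_i$ has diameter at most $8\varepsilon$. This union contains $x$ and lies in $D_{s\cap t}$.

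(3) Choose $t_0,t_1,\dots$ for as long as possible, so that $t_j$ $8^{-j-1}\varepsilon$-supports $x$ and the intersections $t_0\cap\dots\cap t_j$ strictly decrease. The process ends at some $t_k$. By (2) and downward induction on $j$, the set $t_j\cap\dots\cap t_k$ $8^{-j}\varepsilon$-supports $x$. So $t=t_0\cap\dots\cap t_k$ $\varepsilon$-supports $x$. Since the process ended, $t\subseteq\sigma_\eta(x)$ whenever $\eta\le8^{-k-2}\varepsilon$. ∎

For $\eta+2r\le\eta'$ and $r\le\varepsilon$, let $M(\varepsilon,\eta,\eta',r)$ be the set of all $x$ such that:

* $\sigma_\eta(x)=\sigma_{\eta'}(x)$;
* $D_{\sigma_\eta(x)}$ contains an open neighbourhood of $x$ of diameter at most $3\varepsilon$;
* the canonically first such neighbourhood, $U(x)$, contains the ball $B(x,r)$.

For each fixed $\varepsilon$ these sets cover $M$. Indeed, given $x$, take a strictly increasing sequence of values of $\eta$, all small enough for Lemma 4.1(3). Along it $\sigma_\eta(x)$ stabilizes, which gives $\eta$ and $\eta'$. The $\varepsilon$-neighbourhood of a witnessing set gives the second condition. Then take $r$ small.

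Suppose $x,y\in M(\varepsilon,\eta,\eta',r)$ and $d(x,y)<r$. Lemma 4.1(1) gives $\sigma_{\eta'}(y)\subseteq\sigma_\eta(x)$, and likewise with $x,y$ exchanged. So $\sigma_\eta(x)=\sigma_\eta(y)$. Each of $U(x)$ and $U(y)$ contains both points, so $U(x)=U(y)$ by minimality.

Thus the fibres of $x\mapsto U(x)$ on $M(\varepsilon,\eta,\eta',r)$ are at mutual distance at least $r$. Their open $r/3$-neighbourhoods form a discrete family of sets of diameter at most $4\varepsilon$. These countably many families form a base. Their sequence $(\mathcal B_n)$ is definable from $o$, so it lies in $N$.

The usual passage to paracompactness needs no choice. Given an open cover in $N$, keep only those members of $\mathcal B_n$ that lie inside a member of the cover. Let $O_n$ be their union. Replace each remaining $B\in\mathcal B_n$ by
$$B\setminus\bigcup_{m<n}\{x: d(x,M\setminus O_m)\ge2^{-n}\},$$
where $d(x,\emptyset)=\infty$. These open sets refine the cover. They cover $M$: consider the least $n$ with $x\in O_n$. If $x\in O_m$, a small ball around $x$ misses all the new sets with $n$ sufficiently large. Each level is discrete, so the refinement is locally finite.

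This proves ST and completes the proof of Theorem 2.1.

## 5. Proofs of Theorems B and C

### The model

Work in $L$ with $\kappa$ regular and uncountable. In a partial order, write ${\downarrow}a=\{b:b\le a\}$. Call a set *finitely generated* if it is a finite, possibly empty, union of sets ${\downarrow}a$.

A *scaffold* is a well-founded partial order with an injective labelling $\ell_a:{\downarrow}a\to\kappa$ for each point $a$, such that each ${\downarrow}a$ has size $<\kappa$ and each ${\downarrow}a\cap{\downarrow}b$ is finitely generated.

Suppose two scaffolds agree on their intersection $C$, and $C$ is finitely generated in both. Then their union is a scaffold in which both are downward closed. Indeed, for $a,b$ on different sides, ${\downarrow}a\cap{\downarrow}b$ is the intersection of the finitely generated subsets ${\downarrow}a\cap C$ and ${\downarrow}b\cap C$ of $C$.

A forcing condition $p$ consists of a scaffold $S_p$ on a subset of $\kappa$ of size $<\kappa$, together with strings $c_i^p\in2^{<\kappa}$ for $i\in S_p$. Put $q\le p$ if $S_p$ is a downward closed substructure of $S_q$ and $c_i^p\subseteq c_i^q$ for $i\in S_p$. This forcing is $<\kappa$-closed.

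Let $W=L[G]$ be a generic extension. The generic gives a scaffold on $\kappa$ and distinct $c_i\in2^\kappa$. Let $\mathbb A$ be the copy of this scaffold on $A=\{c_i:i<\kappa\}$. Any condition can be extended by a new top point or by a new isolated point. By density and closure:

* every subset of $A$ of size $<\kappa$ has an upper bound;
* there are $\kappa$ many minimal points with any prescribed label and initial segment.

The supports are the finitely generated subsets of $A$. They are closed under unions and intersections.

They are also well-founded. Assign to $s$ the natural sum of the ordinals $\omega^{\operatorname{rk}(a)}$ over its maximal points $a$. Passing to a smaller support removes at least one maximal point, and each new maximal point lies strictly below a removed one. So the sum decreases.

Each point of $s$ is definable from $s$. The finitely many maximal points are ordered lexicographically, and every other point is identified by its label below one of them. Hence each smaller support is definable from $s$.

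For $\delta<\kappa$, a $\delta$-map is a scaffold isomorphism $f$ between supports with $f(a){\restriction}\delta=a{\restriction}\delta$ for all $a$.

### Verification of (C)

Let $u=\bigcup_ks_k$ have index set $J\subseteq\kappa$. Choose $p\in G$ with $J\subseteq S_p$ that forces $\varphi$ of the canonical names for the $s_k$. Let $\delta$ bound the lengths of its strings.

Suppose a $\delta$-map $f$ violates (C). It induces a bijection $J\to J'$ of index sets, which lies in $L$. Choose $q\in G$ that forces $\neg\varphi$ of the images, has $J'\subseteq S_q$, and has strings of length at least $\delta$ on $J'$.

Extend the bijection to a permutation $\pi\in L$ of $\kappa$ with $\pi[S_p\setminus J]\cap S_q=\emptyset$. It acts on conditions by renaming points, and it fixes the canonical name for $\mathbb A$. The scaffolds of $\pi p$ and $q$ meet exactly in $J'$ and agree there. On $J'$ the strings of $q$ extend those of $\pi p$. So $\pi p$ and $q$ are compatible, although they force contradictory statements.

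### Verification of (A)

Let $\delta$ be so large that $a\mapsto a{\restriction}\delta$ is injective on $s\cup t$. The copy of the scaffold $s$ on $\{a{\restriction}\delta:a\in s\}$ belongs to $L$, by closure. So the set of images of $s$ under $\delta$-maps is definable. Let $I$ consist of those images that contain $c$, and let $\sim$ be all of $I^2$. This graph lies in $D_c$.

If $f$ is a $\delta$-map with $f[s]\in I$, then $f$ fixes $c$ pointwise, by the choice of $\delta$. The function $f\cup\mathrm{id}_t$ preserves restrictions to $\delta$, so it is injective. It maps each ${\downarrow}a$ isomorphically onto the set below the image of $a$. Hence it is a $\delta$-map, and (A) holds with $t'=t$.

By Theorem 2.1, $N$ satisfies ONB and ST.

### Dependent choice holds and AC fails

Let $(x_\xi)_{\xi<\lambda}\in W$ be a sequence of elements of $N$, with $\lambda<\kappa$. Some $s={\downarrow}a$ contains supports for all of them. Write $x_\xi=\Phi(s,\alpha_\xi)$. The sequence $(\alpha_\xi)$ lies in $L$, so $(x_\xi)\in D_s$. Thus $N$ is closed under $<\kappa$-sequences in $W$, and it satisfies $\mathrm{DC}_{<\kappa}$.

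Suppose $A$ has a well-order in $D_s$. Then $A\subseteq D_s$. Choose a minimal point $a\notin s$ and write $\{a\}=\Phi(s,\alpha)$. For every $\delta$, some $\delta$-map fixes $s$ and sends $a$ to a different minimal point. This contradicts (C). Theorem B is proved.

### Cohen's model

Now take $\kappa=\omega$, and allow only scaffolds with trivial order and label $0$. Then $A$ is a set of Cohen reals, the supports are its finite subsets, and $N$ is the basic Cohen model. The verifications of (C) and (A) are unchanged. In this model BPI holds and countable choice fails [6]. This proves Theorem C.

## 6. The model for Theorem A

A *locally ordered set* is a set with a linear order on each finite subset. No compatibility between these orders is required. Finite locally ordered sets are rigid and form a Fraïssé class. Let $\Lambda\in L$ be its limit, with universe $\omega$. It is homogeneous and has the *extension property*: every finite extension of a finite substructure can be realized in $\Lambda$ over that substructure.

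Let $W$ be obtained from $L$ by adding Cohen reals $c_{m,k}\in2^\omega$ for $m,k\in\omega$. The *blocks* $B_m=\{c_{m,k}:k\in\omega\}$ are disjoint and dense. Let $\mathbb A$ be the set of blocks, with the structure copied from $\Lambda$. Below, "real" means a member of a block.

A support is a finite set of blocks and reals that contains the block of each of its reals. Its blocks are ordered by $\mathbb A$, and its reals are ordered lexicographically. So the assumptions of Section 2 hold.

For $\delta<\omega$, a $\delta$-map is a bijection between supports that preserves the two sorts, membership of reals in blocks, the structure $\mathbb A$, and the first $\delta$ digits of each real.

A *numbering* is a map $h:B_m\mapsto\gamma(m)$ with $\gamma\in\operatorname{Aut}(\Lambda)^L$. Every embedding of a finite set of blocks into $\Lambda$ extends to a numbering. The structure $\mathbb A$ is ordinal definable from any numbering.

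**Lemma 6.1.** Let $h$ be a numbering and $\bar a=(a_1,\dots,a_n)$ a tuple of distinct reals. Let $m_j$ be the $h$-number of the block of $a_j$. Let $p_\delta$ be the condition that places $a_j{\restriction}\delta$ at coordinate $(m_j,j)$, for each $j$. For any formula $\psi$ with ordinal parameters,
$$W\models\psi(\bar a,h)\iff\exists\delta\ \ p_\delta\Vdash\psi\big((\dot c_{m_j,j})_j,\dot h\big),$$
where $\dot h$ is the canonical name for $B_m\mapsto m$.

*Proof.* Reindex the generic by a permutation in $L$, so that $h$ is the canonical numbering and $a_j=c_{m_j,j}$. This does not change $W$. The implication from right to left is now clear.

Conversely, let $p$ in the generic force $\psi$, and let $\delta$ exceed all digit positions used by $p$. Permutations within blocks that fix the $n$ distinguished coordinates also fix the names in $\psi$. Every $q\le p_\delta$ is compatible with the image of $p$ under such a permutation. Hence $p_\delta$ forces $\psi$. ∎

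**Verification of (C).** Fix a numbering $h$. A statement about supports with union $u$ can be written as $\psi(\bar a,h)$, where $\bar a$ lists the reals of $u$ and the blocks are named by their numbers. Take $\delta$ as in Lemma 6.1. Given a $\delta$-map $f$ on $u$, choose a numbering $h'$ with $h'\circ f=h$ on the blocks of $u$. Then $(f\bar a,h')$ gives the same condition $p_\delta$, so $\psi(f\bar a,h')$ holds.

**Verification of (A).** Let $I$ be the set of images of $s$ under $\delta$-maps that fix $c$ pointwise. Put $s'\sim s''$ if $s'\cap s''=c$. This graph is described by finitely much data over $c$, so it lies in $D_c$. Common neighbours exist by the extension property and the density of the blocks.

Let $f_1[s],\dots,f_n[s]$ be pairwise adjacent, where each $f_k$ is a $\delta$-map fixing $c$. We construct $g$ on $t$, fixing $c$, so that each $f_k\cup g$ is a $\delta$-map.

Send the blocks of $t\setminus c$ to new points. Prescribe the orders on sets of blocks in the range of $f_k\cup g$ by copying them from $s\cup t$. A set that lies in two of these ranges lies in $g[t]$, where the prescriptions agree. A set that contains no new point lies in $f_k[s]$, where its order is already correct. So the extension property realizes the new points as blocks. Send the reals of $t\setminus c$ to distinct unused reals with the required blocks and digits. Then $t'=g[t]$ works.

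By Theorem 2.1, $N$ satisfies ONB and ST.

**The blocks have no linear order in $N$.** Suppose ${\prec}\in D_s$ is such an order, and let $e$ be the set of blocks in $s$. Choose blocks $b_1\prec b_2$ outside $e$ with the same isomorphism type over $e$. The extension property gives $b_3$ such that $(b_2,b_3)$ and $(b_3,b_1)$ both have the type of $(b_1,b_2)$ over $e$. These requirements are consistent, because they overlap only on the sets $e\cup\{b_i\}$. The corresponding maps, extended by the identity on $s$, are $\delta$-maps for every $\delta$. So (C) gives $b_1\prec b_2\prec b_3\prec b_1$, a contradiction.

It remains to prove ACL in this model.

## 7. An integral mean and linear functionals

We show that $N$ satisfies the following principle.

> **LF.** Let $(V_i,v_i)$ be a family in which each $V_i$ is a vector space over a finite prime field and $0\ne v_i\in V_i$. Then there is a family of linear functionals $t_i$ with $t_i(v_i)=1$.

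For one prime at a time, Kátay, Tóth and Vidnyánszky [11] separated the corresponding compactness principle from BPI. We need all primes at once.

### The mean

Let $e$ be a finite locally ordered set. A *measure on $e$* is a finite formal $\mathbb Z$-linear combination of embeddings $e\to\Lambda$. For $d\subseteq e$, restricting the embeddings gives the marginal $\mu|d$. When $e\subseteq\Lambda$, the embeddings correspond to the cosets of the pointwise stabilizer of $e$. So the next lemma provides an integer-valued invariant mean for $\operatorname{Aut}(\Lambda)$.

**Lemma 7.1.** There is a definable, isomorphism-invariant assignment $e\mapsto\mu_e$ of measures of total mass $1$ such that $\mu_e|d=\mu_d$ whenever $d\subseteq e$.

*Proof.* Work in $L$. Call a measure $\beta$ on $d$ *balanced* if its marginals on all proper subsets vanish. Call $i\in d$ *separated* in $\beta$ if no point used at coordinate $i$ is also used at another coordinate.

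*Every balanced measure is a sum of balanced measures with all coordinates separated.* Fix $i$, and let $Y$ be the finite set of points used by $\beta$. For each $y$ used at $i$, choose a new point $y'$ with the same type as $y$ over $Y\setminus\{y\}$. Choose these points distinct. Let $\beta_y$ be the part of $\beta$ with value $y$ at $i$, and obtain $\beta'_y$ from it by replacing $y$ with $y'$. Then
$$\beta=\Big(\sum_y\beta_y'\Big)+\sum_y(\beta_y-\beta'_y).$$
The first sum and each difference are balanced. To see this, note that forgetting a coordinate other than $i$ kills every $\beta_y$ and $\beta_y'$, while forgetting $i$ identifies $\beta_y$ with $\beta'_y$. In each of these pieces $i$ is separated, and previously separated coordinates remain so. Repeat for every coordinate.

*If $d\subseteq e$ and $\beta$ is balanced on $d$, then some measure $\tilde\beta$ on $e$ has $\tilde\beta|d=\beta$ and $\tilde\beta|d'=0$ whenever $d\not\subseteq d'$.* We may assume all coordinates are separated, so each point used has a unique coordinate. The extension property then gives a single map $g$ from $e\setminus d$ to new points such that $f\cup g$ is an embedding for every $f$ occurring in $\beta$. Indeed, the order required on a set depends only on the coordinates of its points, so the requirements do not conflict. Replace each $f$ by $f\cup g$ to obtain $\tilde\beta$. Its marginal on $d'$ is an image of $\beta|(d\cap d')$, which is $0$ if $d\not\subseteq d'$.

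Now define $\mu_e$ by induction on $|e|$, starting with the unit mass on the empty embedding. By rigidity it suffices to treat one $e$ of each isomorphism type. Start with $\nu=0$, and run through the proper subsets $d$ of $e$ in order of nondecreasing size. At stage $d$, the error $\beta=\mu_d-\nu|d$ is balanced. Adding $\tilde\beta$ to $\nu$ corrects this marginal and leaves all earlier ones unchanged. Let $\mu_e$ be the final $\nu$. ∎

### The functionals

Let $V\in N$ be an $\mathbb F_p$-vector space with a nonzero vector $\mathbf 1$, and let $(V,\mathbf 1)\in D_o$. Given a numbering $h$, call a set *$h$-definable* if it is ordinal definable from $h$ and $o$.

**Lemma 7.2.** For each numbering $h$ there is an $h$-definable linear functional on $V$ that sends $\mathbf 1$ to $1$.

*Proof.* A *box* is a finite product of pairwise disjoint basic open subsets of blocks, none of which meets $o$. Boxes are $h$-definable. By Lemma 6.1, if a statement with $h$-definable parameters holds of a tuple of distinct reals outside $o$, then it holds throughout a box around that tuple.

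Run through the $h$-definable subspaces in their canonical well-order, adding each one provided the sum still omits $\mathbf 1$. The resulting subspace is $h$-definable. Pass to the quotient by it. We may thus assume that every nonzero $h$-definable subspace contains $\mathbf 1$. It suffices to show that $V=\mathbb F_p\mathbf 1$.

Suppose not. Every vector is ordinal definable from $h$, $o$ and finitely many reals. So there are a box $U=U_1\times\dots\times U_n$ and an $h$-definable function $v:U\to V\setminus\mathbb F_p\mathbf 1$. For $J\subseteq\{1,\dots,n\}$ and $\bar a,\bar b\in U$, put
$$\Delta_Jv(\bar a,\bar b)=\sum_{E\subseteq J}(-1)^{|E|}\,v(\bar a^E),$$
where $\bar a^E$ has entry $b_j$ for $j\in E$ and entry $a_j$ otherwise.

Shrink $U$ finitely many times, so that each $\Delta_Jv$ either vanishes identically on $U$ or vanishes identically on no subbox. The empty set is of the second kind. Let $J$ be maximal of the second kind. By maximality, $\Delta_Jv$ does not depend on the coordinates outside $J$.

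The values of $\Delta_Jv$ span a nonzero $h$-definable subspace, which must contain $\mathbf 1$. Hence
$$\mathbf 1=\sum_{k=1}^m\lambda_k\,v(\bar a^k),$$
where $m\ge1$, each $\lambda_k\ne0$, and the tuples $\bar a^k\in U$ are distinct and agree outside $J$. If $J=\emptyset$, then $m=1$, contradicting the choice of $v$. So $J\neq\emptyset$.

Apply the first paragraph to the tuple of all reals in this equation. We get a subbox $U'$ around $\bar a^1$ such that, for every $\bar a\in U'$, the equation stays true when every occurrence of each $a_j^1$ is replaced by $a_j$. Apply $\Delta_J$ to this identity in the variable $\bar a$.

The left side becomes $0$. For $k\neq1$ there is $j\in J$ with $a_j^k\ne a_j^1$. The $k$-th term does not depend on $a_j$, so it also becomes $0$. We are left with $\lambda_1\Delta_Jv=0$ on $U'$, contradicting the choice of $J$. ∎

**Proposition 7.3.** $N$ satisfies LF.

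*Proof.* For $(V,\mathbf 1)$ as above, let $t_h$ be the canonically first functional given by Lemma 7.2. We average out the dependence on $h$.

Let $v=\Phi(s,\alpha)\in V$ with $s\supseteq o$. Let $e$ be the set of blocks of $s$, and let $\bar a$ list its reals. The statement $t_h(v)=k$ has the form $\psi(\bar a,h)$ for one fixed formula $\psi$. Its ordinal parameters depend on $h$ only through $f=h{\restriction}e$. By Lemma 6.1, $t_h(v)$ therefore depends on $h$ only through $f$. Denote this value by $t_f(v)$. The forcing criterion in Lemma 6.1 also shows that the map $(s,v,f)\mapsto t_f(v)$ is definable from $o$, with no numbering as a parameter. Put
$$t(v)=\sum_{f:e\to\Lambda}\mu_e(f)\,t_f(v)\in\mathbb F_p.$$

Since $\mu_{e'}|e=\mu_e$, enlarging $s$ does not change this value. So $t$ is well defined, and $t\in D_o$. Computing with a common support shows that $t$ is linear. Since $\mu_e$ has mass $1$, we have $t(\mathbf 1)=1$.

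Now let a family $(V_i,v_i)$ lie in $N\cap D_o$. For each prime $p$, take the direct sum of a line $\mathbb F_p\mathbf 1$ and all the $V_i$ of characteristic $p$, and factor out the vectors $v_i-\mathbf 1$. The vector $\mathbf 1$ remains nonzero. For each $p$, take the first functional in $D_o$ that sends $\mathbf 1$ to $1$. Composing with the maps from the $V_i$ gives the required family in $N$. ∎

## 8. Algebraic closures

**Theorem 8.1 (ZF).** LF implies ACL.

We first record two consequences of LF.

**(i) Every family of nonempty finite sets has a choice function.** Close the family under nonempty subsets. For a member $E$ with $|E|>1$, let $p$ be the least prime dividing $|E|$. Use LF to select a functional on $\mathbb F_p^E$ that sends the constant function $1$ to $1$. Its coefficients sum to $1$, so they are not all equal. The points with least coefficient in $\{0,\dots,p-1\}$ form a proper nonempty subset of $E$. Iterate.

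**(ii) For any set of directed inverse systems of nonempty finite affine spaces over finite prime fields, one can choose a thread in each.** Given such a system, form the direct limit of the spaces of affine functions. Select a functional that sends the constant function $1$ to $1$. At each level it is evaluation at a unique point, and these points form a thread.

Finite Galois theory needs no choice. For a finite simple group $S$, an *$S$-extension* of a field $F$ is a Galois extension with group isomorphic to $S$. An *$S$-closure* of $F$ is an extension that is generated by $S$-extensions of $F$ and contains a copy of every one.

**Lemma 8.2.** Using only selections of types (i) and (ii), one can construct an $S$-closure of $F$, and an $F$-isomorphism between any two $S$-closures.

*Proof.* Let $T$ be the set of pairs $i=(f,\theta)$ such that $F_i=F[X]/(f)$ is an $S$-extension and $\theta:S\to\operatorname{Gal}(F_i/F)$ is an isomorphism. By the primitive element theorem, every $S$-extension is represented in $T$.

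By normality, any $F$-embedding $E\to E'$ between $S$-closures is onto. So for uniqueness it suffices to construct an embedding.

*Case 1: $S=\mathbb Z/p$.* For finite $J\subseteq T$, let $R_J=\bigotimes_{i\in J}F_i$. The group $S^J$ acts on $R_J$ with fixed ring $F$. It therefore acts transitively on the finite nonempty set $X_J$ of maximal ideals. Since $S^J$ is abelian, $X_J$ is an affine space under a quotient of $S^J$. The contraction maps are equivariant, hence affine. By (ii) there is a thread $(\mathfrak m_J)$. The direct limit of the fields $R_J/\mathfrak m_J$ is an $S$-closure.

Let $E,E'$ be $S$-closures. Each finite subextension $M$ of $E$ is Galois with elementary abelian $p$-group, and embeds in $E'$. So $\operatorname{Hom}_F(M,E')$ is an affine space under $\operatorname{Gal}(M/F)$. The restriction maps are affine, and a thread gives an embedding $E\to E'$.

*Case 2: $S$ is nonabelian.* A finite tensor product of pairwise nonisomorphic $S$-extensions is a field. Indeed, the Galois group of a compositum is a subgroup of $S^n$ that projects onto each factor with pairwise distinct kernels. Such a subgroup is all of $S^n$. Taking direct limits, arbitrary tensor products of this kind are fields.

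Call $i,j\in T$ equivalent if there is an $S$-equivariant $F$-isomorphism $F_i\to F_j$. Such an isomorphism is unique, because $S$ has trivial centre. Identifying the fields of a class along these isomorphisms gives a canonical field for that class. Each isomorphism type of $S$-extension corresponds to at most $|\operatorname{Aut}S|$ classes. Use (i) to select one class for each type. The tensor product of the selected fields is an $S$-closure.

Any $S$-closure $E$ is the tensor product of the distinct $S$-extensions it contains. Use (i) to select an embedding of each of them into $E'$. Together these give an embedding $E\to E'$. ∎

*Proof of Theorem 8.1.* Fix a sequence $(S_n)$ in which every finite simple group occurs infinitely often.

We shall apply Lemma 8.2 $\omega$ times, and this does not require DC. Each application raises ranks by only a finite amount, once they are infinite. So all objects involved have rank below an ordinal fixed in advance. By (i) and (ii), we can fix the selections for all objects below that rank before starting.

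*Existence.* Given a field $K$, put $K_0=K$ and let $K_{n+1}$ be an $S_n$-closure of $K_n$. The direct limit $K_\omega$ is separable algebraic over $K$.

Let $g\in K[X]$ be separable. Its Galois groups over the fields $K_n$ decrease, so they stabilize at a finite group $Q$. Suppose $Q\ne1$. Choose $n$ beyond the point of stabilization such that $S_n$ is a quotient of $Q$. The splitting field of $g$ over $K_n$ contains an $S_n$-extension of $K_n$. Inside a splitting field of $g$ over $K_{n+1}$, normality forces this extension to lie in $K_{n+1}$. So the Galois group decreases again, a contradiction.

Thus $K_\omega$ is a separable closure of $K$. Its perfect closure is constructed canonically and is an algebraic closure of $K$.

*Uniqueness.* Let $\Omega,\Omega'$ be algebraic closures of $K$. Inside $\Omega$, put $K_0=K$ and let $K_{n+1}$ be generated over $K_n$ by all $S_n$-extensions of $K_n$ in $\Omega$. Define $K_n'$ in $\Omega'$ in the same way. Each step is an $S_n$-closure.

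By Lemma 8.2, the identity on $K$ extends successively to isomorphisms $K_n\to K'_n$. By the argument above, their union is an isomorphism between the separable closures of $K$ in $\Omega$ and $\Omega'$. It extends uniquely to their perfect closures, which are $\Omega$ and $\Omega'$. ∎

Proposition 7.3 and Theorem 8.1 show that the model of Section 6 satisfies ACL. This completes the proof of Theorem A.
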